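\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.94in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathscr H}
\newcommand{\rH}{\widetilde{\mathscr H}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eps}{\varepsilon}
\title{RESOLUTION OF NONSINGULARITIES\texorpdfstring{\\}{ }IN ARBITRARY DIMENSION}
\author{Claude}
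\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every smooth variety over $\mathbb C_p$ has a basis of Zariski open subsets satisfying resolution of nonsingularities: each divisorial valuation acquires a non-uniruled residue field in some finite \'etale cover. The same holds for the moduli spaces $M_{0,r}$ and all their smooth subvarieties. For curves, results of this kind are due to Tamagawa, Lepage and Mochizuki--Tsujimura. The property does not pass to products, and we show that it fails for every product of two curves. Our main tool is an approximation theorem. At any Berkovich point of $M_{0,r}$, a polynomial in the coordinates whose value is a principal unit can be approximated by units on finite \'etale covers. These units are constructed from the contracting inverse branches of a Belyi polynomial.
\end{abstract}

\section{Introduction}

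Tamagawa \cite{Tamagawa} proved that any closed point on the stable reduction of a hyperbolic curve over $\overline{\mathbb Q}_p$ lies below a singular point on the stable reduction of some finite \'etale cover. He called this \emph{resolution of nonsingularities}. A stronger form asserts that every semistable model of the curve is dominated by the stable model of a cover. Lepage \cite{Lepage} established it for Mumford curves, and Mochizuki and Tsujimura \cite{MT} for all hyperbolic curves over $\overline{\mathbb Q}_p$. These theorems make valuations visible to the fundamental group. They are used in the study of the $p$-adic section conjecture \cite{PopStix} and in the proof of the absolute Grothendieck conjecture for $p$-adic curves \cite{MT}.

For varieties of higher dimension, Schmidt and Stix \cite{SchmidtStix} and Hoshi \cite{Hoshi} have constructed anabelian Zariski neighborhoods. To our knowledge, however, resolution of nonsingularities has not been established for any variety of dimension at least two. Stable models are not available in general, so we formulate the property in terms of valuations. Put $C=\mathbb C_p$ and $k=\overline{\mathbb F}_p$. A point $x$ of the Berkovich space of a $C$-variety $U$ is \emph{divisorial} if the residue field $\rH(x)$ of $\cH(x)$ has transcendence degree $\dim U$ over $k$.

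\begin{definition}\label{def:RNS}
A smooth connected $C$-variety $U$ satisfies \textbf{resolution of nonsingularities} if, for every divisorial point $x\in U^{\an}$, there is a connected finite \'etale cover $Y\to U$ such that $\rH(y)$ is not uniruled for any $y\in Y^{\an}$ above $x$.
\end{definition}

The theory of curves cannot be applied one coordinate at a time: we show in Proposition~\ref{prop:product} that no product of two curves has this property. In particular it fails for $(\PP^1\smallsetminus\{0,1,\infty\})^2$. Our main result implies that it holds once the diagonal is removed, and likewise in every dimension. Recall that
\[
 M_{0,r+3}=\{(v_1,\dots,v_r)\in\mathbb A^r : v_i\neq0,1,\ \ v_i\neq v_j\text{ for }i\neq j\}.
\]

\begin{theorem}\label{thm:main-intro}
Let $U$ be a smooth connected $C$-variety of dimension $n\geq1$, with a morphism to $M_{0,r+3}$ that is generically finite onto its image. Then $U$ satisfies resolution of nonsingularities. The cover can be chosen so that each $\rH(y)$ is a finite extension of the function field of a product of $n$ curves of genus at least two.
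\end{theorem}

The hypothesis can always be arranged locally for the Zariski topology.

\begin{corollary}\label{cor:basis}
Every smooth connected $C$-variety of positive dimension has a basis of Zariski open subsets satisfying resolution of nonsingularities.
\end{corollary}

The open subset is chosen once and works for all divisorial points. In terms of integral models, the theorem says that components created by arbitrary blow-ups can no longer be blown down after a suitable cover.

\begin{corollary}\label{cor:models}
Let $K/\Qp$ be finite, and let $U$ be a $K$-variety such that $U_C$ is as in Theorem~\ref{thm:main-intro}. Let $\mathscr X$ be a normal integral $\cO_K$-scheme of finite type with function field $K(U)$. There is a connected finite \'etale cover $Y\to U$ with the following property. Let $L$ be a finite extension of $K(Y)$, and let $\mathscr Y$ be a regular integral proper $\cO_K$-scheme with function field $L$. Then every irreducible component of the special fiber of the normalization of $\mathscr X$ in $L$ occurs, as a valuation of $L$, among the components of the special fiber of $\mathscr Y$.
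\end{corollary}

In dimension one these statements give nothing new. Our covers may be highly ramified at the boundary, and we do not decide whether any proper variety of dimension at least two satisfies Definition~\ref{def:RNS}.

Two ideas in the proof come from earlier work. Lepage \cite{Lepage} approximates a local function by global Kummer classes in order to produce Artin--Schreier curves in the reduction, and our last step follows him. Anderson and Ihara \cite{AndersonIhara} construct units as cross-ratios of cusps on towers of genus zero covers, and we use their construction in families.

\subsection{Proof Strategy}

\medskip\noindent
\textbf{Configurations and Units.}
A point $x$ determines a finite subset $\{0,1,\infty,v_1(x),\dots,v_r(x)\}$ of the projective line. We pull it back repeatedly along maps branched only over points already present. All the resulting cross-ratios are values of units on finite \'etale covers of $U$. Their logarithms lie in a closed $\Qp$-vector space $\cL$, and we aim to show that $\cL$ contains every polynomial in the $v_i(x)$.

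\medskip\noindent
\textbf{Contraction.}
We choose a Belyi polynomial with two contracting inverse branches on a large disc. Iteration produces as many small copies of the configuration as we wish. In the limit all copies have the same shape, described by a linearizing coordinate, while their positions and scales belong to $\Qp$.

\medskip\noindent
\textbf{Multiplication by Double Covers.}
Take the double cover branched at two nearby points. On one sheet, the other small copies are almost unchanged. On the other sheet, they are scaled by a multiple of the square of the difference of the branch points. This lets us multiply quantities coming from different coordinates, and it is here that we need the conditions $v_i\neq v_j$.

\medskip\noindent
\textbf{Artin--Schreier Residue Fields.}
For a polynomial $f$ with $|f(x)|\leq1$ we can now approximate $1+(\zeta_p-1)^pf$ by a unit. A $p$-th root of this unit solves $\eta^p-\eta=\tilde f$ in the residue field. Doing so for powers of a transcendence basis gives the required product of curves.

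\section{Review of Divisorial Valuations and Belyi Maps}

In this section we fix our notation and recall the classical results that we use.

\subsection{Divisorial Points and Ruled Fields}

For analytic spaces we refer to \cite{Berkovich}. A tilde denotes the residue field of a valued field, or the residue class of an element. Let $F/C$ be finitely generated of transcendence degree $n$, with an absolute value extending that of $C$, and suppose that $\widetilde F/k$ also has transcendence degree $n$. Lifts $t_1,\dots,t_n$ of a transcendence basis of $\widetilde F$ are algebraically independent, and the absolute value restricts to the Gauss norm on $C(t_1,\dots,t_n)$. The field $F$ is finite over this subfield, and $|C^\times|$ is divisible. Hence
\begin{equation}\label{eq:divisorial}
 |F^\times|=|C^\times|\qquad\text{and}\qquad \widetilde F/k\text{ is finitely generated}.
\end{equation}
The divisorial points of $U^{\an}$ are the absolute values of this kind on $C(U)$. A finitely generated field over $k$ is \emph{uniruled} if it has a finite extension of the form $E(t)$, with $k\subset E$ and $t$ transcendental over $E$.

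\begin{theorem}[Abhyankar, \cite{Abhyankar} Proposition 3]\label{thm:abhyankar}
Let $R$ be a regular local ring of dimension $c\geq2$, with residue field $\kappa$. Let $w$ be a valuation of its fraction field that dominates $R$ and whose residue field has transcendence degree $c-1$ over $\kappa$. Then this residue field has the form $E(t)$, with $\kappa\subset E$ and $t$ transcendental over $E$.
\end{theorem}

Fix an integer $\nu\geq5$ prime to $p$. Let $Z/\Fp$ be the smooth projective curve with affine equation
\begin{equation}\label{eq:Z}
 \eta^p-\eta=t^\nu.
\end{equation}
It is geometrically connected, of genus $(p-1)(\nu-1)/2\geq2$.

\begin{lemma}[Absence of rulings]\label{lem:ruling}
Let $E$ be a field of characteristic $p$. Every embedding of $\Fp(Z^n)$ in a rational function field $E(t)$ has image in $E$. In particular, no finite extension of $k(Z^n)$ is uniruled.
\end{lemma}
\begin{proof}
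The embedding gives $n$ morphisms $\PP^1_E\to Z_E$. They are constant because $Z$ has positive genus. For the second assertion, note that if $E(t)$ is finite over $k(Z^n)$, then $E$ has transcendence degree $n-1$ over $\Fp$.
\end{proof}

\subsection{Belyi Maps}

Fix an embedding $\overline{\mathbb Q}\subset C$; its image is dense. A \emph{Belyi map} is a nonconstant $\beta\in\overline{\mathbb Q}(z)$ whose critical values lie in $\{0,1,\infty\}$. Belyi's original construction gives the following polynomial form of his theorem.

\begin{theorem}[Belyi \cite{Belyi}]\label{thm:belyi}
For every finite set $\Sigma\subset\overline{\mathbb Q}$ there is a Belyi map $\beta\in\mathbb Q[z]$ with $\beta(\Sigma)\subset\{0,1\}$.
\end{theorem}

\section{Admissible Configurations and Units on \'Etale Covers}
\label{sec:config}

\paragraph{Setup.} In Sections~\ref{sec:config}--\ref{sec:density}, $U$ is a smooth connected $C$-variety, $v=(v_1,\dots,v_r)\colon U\to M_{0,r+3}$ is any morphism, and $x\in U^{\an}$ is any point. Let $\Omega$ be a completed algebraic closure of $\cH(x)$, and let $\bar x\in U(\Omega)$ be the associated point.

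A \emph{pointed cover} is a connected finite \'etale cover $Y\to U$ together with a lift $\bar y\in Y(\Omega)$ of $\bar x$. It determines a point $y\in Y^{\an}$ above $x$ and an isometric embedding $\cH(y)\subset\Omega$. Any two pointed covers are dominated by a third. Therefore
\[
 \cU=\{u(\bar y): (Y,\bar y)\text{ a pointed cover},\ u\in\cO(Y)^\times\}
\]
is a subgroup of $\Omega^\times$ containing $C^\times$. It contains all roots of each of its elements, since extracting a root of a unit is finite \'etale in characteristic zero.

\begin{definition}[Admissible configurations]
A finite set $T\subset\PP^1(\Omega)$ with at least three elements is \textbf{admissible} if there are a pointed cover $(Y,\bar y)$ and pairwise disjoint sections of $\PP^1_Y\to Y$ whose values at $\bar y$ form a $\mathrm{PGL}_2(\Omega)$-translate of $T$.
\end{definition}

Admissibility is invariant under M\"obius transformations. The basic example is
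\begin{equation}\label{eq:S}
 S=\{0,1,\infty,v_1(\bar x),\dots,v_r(\bar x)\}.
\end{equation}

\begin{lemma}[Operations on configurations]\label{lem:operations}
Let $T$ be admissible.
\begin{enumerate}
\item If $0,\infty,a,b$ are distinct points of $T$, then $b/a\in\cU$.
\item If $0,1,\infty\in T$ and $\beta$ is a Belyi map, then $\beta^{-1}(T)$ is admissible.
\item If $J\in\Omega(z)$ has degree two and both of its critical values lie in $T$, then $J^{-1}(T)$ is admissible.
\end{enumerate}
\end{lemma}
\begin{proof}
Any three disjoint sections of $\PP^1_Y$ can be moved to $0,1,\infty$ by an automorphism over $Y$. The remaining sections then become morphisms $Y\to\PP^1\smallsetminus\{0,1,\infty\}$. Doing this for the sections corresponding to $0,a,\infty$ turns the section corresponding to $b$ into a unit with value $b/a$. This proves (1).

For (2), normalize the sections corresponding to $0,1,\infty$ in the same way. The values of the sections at $\bar y$ are then exactly the points of $T$. The reduced inverse image of $\{0,1,\infty\}$ under $\beta$ is a set of constant sections. The inverse image of each remaining section is finite \'etale over $Y$. Over a larger pointed cover, all these inverse images split into sections. These are pairwise disjoint, and their values form $\beta^{-1}(T)$.

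For (3), choose a M\"obius transformation $A$ that sends $0,\infty$ to the critical values of $J$ and $1$ to a third point of $T$. Then $A^{-1}\circ J$ is the square of a M\"obius transformation. Apply (2) to $A^{-1}(T)$ and $\beta(z)=z^2$.
\end{proof}

Call $u\in\Omega$ a \emph{principal unit} if $|u-1|<1$. The logarithm is a homomorphism on principal units, with kernel $\mu_{p^\infty}$. Define
\[
 \cL=\text{the closure in $\Omega$ of }\{\log u: u\in\cU,\ |u-1|<1\}.
\]

\begin{lemma}[The space of logarithms]\label{lem:logs}
The set $\cL$ is a closed $\Qp$-vector subspace of $\Omega$. A principal unit $w$ with $\log w\in\cL$ belongs to the closure of $\cU$.
\end{lemma}
\begin{proof}
A principal unit has, for each $N$, an $N$-th root that is a principal unit. The logarithms in the definition therefore form a $\mathbb Q$-vector space, and its closure is a $\Qp$-vector space.

Let $0<\eps<|p|^{1/(p-1)}$, and choose a principal unit $u\in\cU$ with $|\log u-\log w|<\eps$. Then $u/w=\zeta\exp(\log u-\log w)$ for some $\zeta\in\mu_{p^\infty}$. Thus $\zeta^{-1}u\in\cU$ and $|\zeta^{-1}u-w|<\eps$.
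\end{proof}

\section{Contraction by a Belyi Polynomial}
\label{sec:contraction}

We shall obtain elements of $\cL$ from pairs of points that approach each other in a sequence of admissible configurations. The following definition records the rates at which several pairs do so.

\begin{definition}[Realizable tuples]\label{def:realizable}
A tuple $(d_1,\dots,d_N)\in(\Omega^\times)^N$ is \textbf{realizable} if there are distinct elements $e_1,\dots,e_N\in\Qp^\times$ and, for all large integers $l$, an admissible set $T_l\supset\{0,\infty\}$, points $a_{i,l},b_{i,l}\in T_l\cap\Omega$, and scalars $\eps_{i,l}\in\Qp^\times$, such that as $l\to\infty$,
\[
 \eps_{i,l}\longrightarrow0,\qquad
 a_{i,l}\longrightarrow e_i,\qquad
 \frac{b_{i,l}-a_{i,l}}{\eps_{i,l}}\longrightarrow d_i
 \qquad(1\leq i\leq N).
\]
\end{definition}

\begin{lemma}[A single pair]\label{lem:single}
If $(d)$ is realizable, then $d\in\cL$.
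\end{lemma}
\begin{proof}
For large $l$ the points $0,\infty,a_l,b_l$ are distinct. By Lemma~\ref{lem:operations}(1), the ratios $b_l/a_l$ belong to $\cU$. They tend to $1$, and $\log u/(u-1)\to1$ as $u\to1$. Hence
\[
 \frac{e}{\eps_l}\log\frac{b_l}{a_l}\longrightarrow d.
\]
Since $e/\eps_l\in\Qp$, Lemma~\ref{lem:logs} applies.
\end{proof}

Fix an admissible set $T$ containing $0,1,\infty$, and put $T^\circ=T\smallsetminus\{\infty\}$. Choose $R\geq1$ in $|\Qp^\times|$ such that $T^\circ$ lies in the disc
\[
 D=\{w\in\Omega:|w|\leq R\}.
\]
Let $\cA$ be the Banach algebra of power series with coefficients in $\Qp$ that converge on $D$, with the supremum norm. For a power $m>1$ of $p$, put
\[
 c=\frac{(m+1)^{m+1}}{m^m},\qquad B(z)=c\,z^{2m}(1-z^2).
\]
The finite critical points of $B$ are $z=0$, with value $0$, and the roots of $z^2=m/(m+1)$, with value $1$. Thus $B$ is a Belyi map. Moreover $B(0)=B(1)=0$. By Lemma~\ref{lem:operations}(2), every iterated inverse image $B^{-l}(T)$ is admissible and contains $0,1,\infty$.

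We have $|c|=|m|^{-m}$. Fix $m$ so large that
\[
 \theta:=R/|4c|<1,
\]
and put $\rho=|2c|^{-1}$. Then $\rho\leq\theta$.

\begin{lemma}[Two contracting branches]\label{lem:branches}
There is $g\in\cA$ with $B(g(w))=B(-g(w))=w$ on $D$. The maps $g$ and $-g$ multiply all distances by $\rho$, and their images are disjoint subsets of $D\smallsetminus\{0\}$.
\end{lemma}
\begin{proof}
We have $B(1+2t)=-4cP(t)$, where $P(t)=t(1+t)(1+2t)^{2m}$. Let $Q\in t+t^2\mathbb Z[[t]]$ be the compositional inverse of $P$, and set
\[
 g(w)=1+2Q\bigl(-w/(4c)\bigr).
\]
This converges on $D$ because $\theta<1$. It satisfies $B(g(w))=w$, and $B$ is even. The integrality of the coefficients of $Q$ gives
\begin{equation}\label{eq:difference}
 g(w)-g(w')=-\frac{w-w'}{2c}\bigl(1+E(w,w')\bigr),
\end{equation}
where $E$ is a power series over $\Qp$, convergent and bounded by $\theta$ on $D\times D$. This proves the assertion about distances. Finally $|g(w)-1|<|2|$. The two images therefore lie in the open discs of radius $|2|$ about $1$ and $-1$. These discs are disjoint and consist of points of absolute value one.
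\end{proof}

The contraction $g$ preserves the complete metric space $D\cap\Qp$, so it has a fixed point $\xi\in D\cap\Qp$. Put $\mu=g'(\xi)\in\Qp$; then $|\mu|=\rho$. We write $g^l$ for the $l$-th iterate. The classical linearization at an attracting fixed point holds here on the whole disc.

\begin{lemma}[The linearizing coordinate]\label{lem:linearize}
The functions $\mu^{-l}(g^l-\xi)$ converge in $\cA$ to a function $\Phi$ that maps $D$ to $D$. There is $\Psi\in\cA$ with $\Psi(\Phi(w))=w$ on $D$. In particular, $\Phi$ is injective.
\end{lemma}
\begin{proof}
By \eqref{eq:difference}, we can write $g(w)-\xi=\mu(w-\xi)(1+H(w))$, where $H\in\cA$, $\|H\|\leq\theta$ and $H(\xi)=0$. It follows that $|H(w)|\leq\theta|w-\xi|/R$, and hence that $\|H\circ g^j\|\leq\theta\rho^j$. The products
\[
 \mu^{-l}(g^l(w)-\xi)=(w-\xi)\prod_{j=0}^{l-1}\bigl(1+H(g^j(w))\bigr)
\]
therefore converge in $\cA$, and the limit satisfies $\|\Phi-(w-\xi)\|\leq\theta R$.

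Rescale $D$ to the unit disc by a power of $p$. Then $\Phi$ becomes an element of $\mathbb Z_p\langle w\rangle$ that reduces to a translation modulo $p$. The endomorphism $w\mapsto\Phi$ of the $p$-adically complete and torsion-free ring $\mathbb Z_p\langle w\rangle$ is bijective modulo $p$, hence bijective. The preimage of $w$ gives $\Psi$.
\end{proof}

Put
\[
 \Delta=\{\Phi(z')-\Phi(z): z,z'\in T^\circ,\ z\neq z'\}\subset\Omega^\times.
\]

\begin{proposition}[Many small copies]\label{prop:copies}
Every finite tuple of elements of $\Delta$, with repetitions allowed, is realizable.
\end{proposition}
\begin{proof}
Write the entries as $d_i=\Phi(z_i')-\Phi(z_i)$ for $1\leq i\leq N$. Choose $j\geq1$ with $2^j\geq N$. Let $h_1,\dots,h_N\in\cA$ be the compositions given by $N$ distinct words of length $j$ in the maps $g$ and $-g$. By Lemma~\ref{lem:branches}, their images are pairwise disjoint and avoid $0$, and their derivatives do not vanish. Set
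\[
 T_l=B^{-(j+l)}(T),\qquad a_{i,l}=h_i(g^l(z_i)),\qquad b_{i,l}=h_i(g^l(z_i')),
\]
\[
 e_i=h_i(\xi),\qquad \eps_{i,l}=h_i'(\xi)\mu^l.
\]
The points $a_{i,l},b_{i,l}$ belong to $T_l$, and the $e_i$ are distinct elements of $\Qp^\times$. Both $g^l(z_i)$ and $g^l(z_i')$ tend to $\xi$, so the difference quotient of the power series $h_i$ at these two points tends to $h_i'(\xi)$. Lemma~\ref{lem:linearize} now gives $(b_{i,l}-a_{i,l})/\eps_{i,l}\to d_i$.
\end{proof}

\section{Double Covers and the Density of Units}
\label{sec:density}

We now use one small pair as the branch locus of a double cover, and follow the effect on the other pairs.

\begin{proposition}[Multiplication]\label{prop:multiply}
If $(d_1,d_2,\dots,d_N)$ is realizable and $N\geq2$, then so is
\[
 (d_1d_2^2,\,d_3,\dots,d_N).
\]
\end{proposition}
\begin{proof}
Take data as in Definition~\ref{def:realizable}. We suppress the index $l$, and all limits are taken as $l\to\infty$. Put
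\[
 o=\frac{a_2+b_2}{2},\qquad s=\frac{b_2-a_2}{4},\qquad J(w)=w+\frac{s^2}{w-o}.
\]
Then $o\to e_2$ and $s/\eps_2\to d_2/4$. In particular $s\to0$, and $s\neq0$ for large $l$. The critical points of $J$ are $o\pm s$, with values $b_2$ and $a_2$. By Lemma~\ref{lem:operations}(3), the set $J^{-1}(T_l)$ is admissible. It contains $\infty$.

Let $z$ be one of the points $0,a_i,b_i$ with $i\neq2$. Then $z-o$ has a nonzero limit. The preimages of $z$ are the points $o+W$, where
\[
 W^2-(z-o)W+s^2=0.
\]
For large $l$ we have $|s|<|z-o|$. The Newton polygon then shows that there is one root $W_z$ of absolute value $|z-o|$. The other root is $s^2/W_z$, which tends to zero. Write
\[
 z^+=o+W_z,\qquad z^-=o+s^2/W_z.
\]
Since the two roots have sum $z-o$, we get $z^+-z\to0$. Also $z^-\to e_2$.

For $i\neq2$, subtracting the equations $z=o+W_z+s^2/W_z$ for $z=b_i$ and $z=a_i$ gives
\begin{equation}\label{eq:outer}
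 b_i-a_i=(b_i^+-a_i^+)\Bigl(1-\frac{s^2}{W_{a_i}W_{b_i}}\Bigr).
\end{equation}
Here $W_{a_i}W_{b_i}\to(e_i-e_2)^2\neq0$. Consequently $(b_i^+-a_i^+)/\eps_i\to d_i$. On the other sheet,
\begin{equation}\label{eq:inner}
 b_1^--a_1^-=-\frac{s^2}{W_{a_1}W_{b_1}}\,(b_1^+-a_1^+).
\end{equation}
It follows that
\[
 \frac{b_1^--a_1^-}{\eps'}\longrightarrow d_1d_2^2,
 \qquad\text{where}\quad
 \eps'=-\frac{\eps_1\eps_2^2}{16(e_1-e_2)^2}\in\Qp^\times.
\]

Use the pair $(a_1^-,b_1^-)$, which tends to $e_2$, and the pairs $(a_i^+,b_i^+)$ for $i\geq3$, which tend to $e_i$. Finally, translate $J^{-1}(T_l)$ by $-0^+$, so that it contains both $0$ and $\infty$. Since $0^+\to0$, this changes neither the limits nor the differences.
\end{proof}

\begin{proposition}[Polynomials in a configuration]\label{prop:ring}
If $T$ is admissible and contains $0,1,\infty$, then $\cL$ contains the $\Qp$-subalgebra of $\Omega$ generated by $T^\circ$.
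\end{proposition}
\begin{proof}
Use the notation of Section~\ref{sec:contraction}, and put $\delta=\Phi(1)-\Phi(0)$. This element lies in $\Delta\cap\Qp^\times$. For $N\geq0$ and $d_1,\dots,d_N\in\Delta$, the tuple $(\delta,d_1,\dots,d_N)$ is realizable by Proposition~\ref{prop:copies}. Applying Proposition~\ref{prop:multiply} $N$ times and then Lemma~\ref{lem:single}, we obtain
\[
 \delta\,d_1^2\cdots d_N^2\in\cL.
\]
Thus $\cL$ contains the unital $\Qp$-algebra $A$ generated by the squares of the elements of $\Delta$. It also contains the closure $\overline A$, which is again an algebra.

For $z\in T^\circ$ we have
\[
 (\Phi(z)-\Phi(0))^2-(\Phi(z)-\Phi(1))^2=2\delta\,(\Phi(z)-\Phi(0))-\delta^2.
\]
The left side lies in $A$. Since $2\delta\in\Qp^\times$ and $\Phi(0)\in\Qp$, this gives $\Phi(z)\in A$. Finally, $z=\Psi(\Phi(z))$ is a limit of polynomials in $\Phi(z)$ over $\Qp$. Hence $T^\circ\subset\overline A$.
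\end{proof}

\begin{theorem}[Approximation by units]\label{thm:units}
Let $f\in\cO(U)$ be a polynomial in $v_1,\dots,v_r$ with coefficients in $C$, and suppose that $|f(\bar x)-1|<1$. For every $\eps>0$ there are a pointed cover $(Y,\bar y)$ and a unit $u\in\cO(Y)^\times$ such that
\[
 |u(\bar y)-f(\bar x)|<\eps.
\]
\end{theorem}
\begin{proof}
Let $\alpha\in\overline{\mathbb Q}$. Theorem~\ref{thm:belyi} gives a Belyi polynomial $\beta\in\mathbb Q[z]$ mapping $\{0,1,\alpha\}$ into $\{0,1\}$. With $S$ as in \eqref{eq:S}, the set $T=\beta^{-1}(S)$ is admissible and contains $0,1,\infty,\alpha$. Each $v_i(\bar x)$ is the value of $\beta$ at a point of $T^\circ$. Proposition~\ref{prop:ring} therefore gives
\[
 \Qp[\alpha,v_1(\bar x),\dots,v_r(\bar x)]\subset\cL.
\]
Now vary $\alpha$. Since $\overline{\mathbb Q}$ is dense in $C$, the space $\cL$ contains the closure of $C[v_1(\bar x),\dots,v_r(\bar x)]$. The power series for the logarithm shows that $\log f(\bar x)$ belongs to this closure. Apply Lemma~\ref{lem:logs}.
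\end{proof}

\section{Artin--Schreier Residue Fields and Resolution of Nonsingularities}

We pass from units to residue fields by the usual degeneration of Kummer covers to Artin--Schreier covers \cite{SOS}.

\begin{proposition}[Prescribed Artin--Schreier equations]\label{prop:AS}
In the setup of Section~\ref{sec:config}, let $f$ be a polynomial in $v_1,\dots,v_r$ over $C$ with $|f(\bar x)|\leq1$. Let $\tilde f\in\rH(x)$ be its residue class. There is a pointed cover $(Y,\bar y)$ such that $\eta^p-\eta=\tilde f$ has a solution in $\rH(y)$.
\end{proposition}
\begin{proof}
Put $\lambda=\zeta_p-1$, where $\zeta_p$ is a primitive $p$-th root of unity. Apply Theorem~\ref{thm:units} to $1+\lambda^pf$ with $\eps=|\lambda|^p$. We obtain a unit $u$ such that
\[
 u(\bar y)=1+\lambda^pf',\qquad |f'-f(\bar x)|<1.
\]
After enlarging the pointed cover, we may write $u=w^p$ with $w\in\cO(Y)^\times$. The element $(w(\bar y)-1)/\lambda$ of $\cH(y)$ is a root of
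\[
 \frac{(1+\lambda X)^p-1}{\lambda^p}-f'.
\]
Since $p/\lambda^{p-1}$ has residue class $-1$, this monic polynomial has integral coefficients and reduces to $X^p-X-\tilde f$. Its roots are therefore integral, and reduction gives the required solution.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}[Resolution of a divisorial point]\label{thm:main}
Let $U$ be as in Theorem~\ref{thm:main-intro}, and let $x\in U^{\an}$ be divisorial. There is a connected finite \'etale Galois cover $Y\to U$ such that, for every $y\in Y^{\an}$ above $x$, the field $\rH(y)$ is a finite extension of $k(Z^n)$. None of these fields is uniruled.
\end{theorem}
\begin{proof}
The field $C(U)$ is finite over its subfield $F=C(v_1,\dots,v_r)$. Give both fields the absolute value defined by $x$. Then $\widetilde F$ has transcendence degree $n$ over $k$.

An element of $F$ of absolute value one is a quotient of two polynomials in the $v_i$ of equal absolute value. By \eqref{eq:divisorial}, we may scale both polynomials by the same constant so that they have absolute value one. Thus $\widetilde F$ is generated as a field by residue classes of polynomials. Choose polynomials $f_1,\dots,f_n$ of absolute value one whose residue classes are algebraically independent over $k$.

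Apply Proposition~\ref{prop:AS} to $f_1^\nu,\dots,f_n^\nu$, and take a Galois pointed cover dominating the resulting covers. Then $\rH(y)$ contains elements $\eta_i$ with
\[
 \eta_i^p-\eta_i=\tilde f_i^{\,\nu}\qquad(1\leq i\leq n).
\]
By \eqref{eq:Z}, the pairs $(\tilde f_i,\eta_i)$ define a $k$-morphism $\operatorname{Spec}\rH(y)\to Z_k^n$. The target is integral of dimension $n$, and the $\tilde f_i$ are algebraically independent. The image is therefore the generic point, and $k(Z^n)$ embeds in $\rH(y)$. The extension is finite because $y$ is divisorial.

The Galois group acts transitively on the points above $x$, so the same conclusion holds at each of them. The last assertion is Lemma~\ref{lem:ruling}.
\end{proof}

This proves Theorem~\ref{thm:main-intro}.

\begin{proof}[Proof of Corollary~\ref{cor:basis}]
Let $P$ be a closed point of an affine open subset $V$. Choose generators $v_1,\dots,v_r$ of the $C$-algebra $\cO(V)$. After adding constants to them, we may assume that $0,1,v_1(P),\dots,v_r(P)$ are distinct. Let $U\subset V$ be the open subset where all the functions $v_i$, $v_i-1$ and $v_i-v_j$ for $i\neq j$ are invertible. It contains $P$, and $v$ embeds it in $M_{0,r+3}$. Theorem~\ref{thm:main} applies to $U$. As $P$ varies, these open subsets cover $V$.
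\end{proof}

\subsection{Integral Models}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
The components of the special fiber of $\mathscr X$ define finitely many valuations $w_1,\dots,w_h$ of $K(U)$. Their residue fields have transcendence degree $n$ over $\Fp$. Extend each $w_i$ to a divisorial point $x_i$ of $U_C^{\an}$. Theorem~\ref{thm:main} gives a cover $Y_i$ and a point $y_i$ above $x_i$ such that $\rH(y_i)$ contains $\Fp(Z^n)$.

In characteristic zero, finite \'etale covers are invariant under extension of algebraically closed base fields. Hence $Y_i$ is defined over a finite extension $K_i$ of $K$. The field $\overline K(Y_i)$ is dense in $\cH(y_i)$. After enlarging $K_i$, we may therefore assume that the finitely many generators of $\Fp(Z^n)$ are residue classes of elements of $K_i(Y_i)$.

Let $Y\to U$ be a connected finite \'etale Galois cover dominating all these covers. The extensions of $w_i$ to $K(Y)$ are conjugate, so each of their residue fields contains a copy of $\Fp(Z^n)$. The same is then true of the residue field $\kappa(w)$ of any extension $w$ of $w_i$ to $L$. These $w$ are exactly the valuations attached to the components in the statement.

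By properness, $w$ has a center $z$ on the special fiber of $\mathscr Y$. Let $c$ be its codimension in $\mathscr Y$. The fields $\kappa(z)$ and $\kappa(w)$ have transcendence degrees $n+1-c$ and $n$ over $\Fp$. If $c\geq2$, Theorem~\ref{thm:abhyankar} gives $\kappa(w)=E(t)$, with $E$ of transcendence degree $n-1$. This contradicts Lemma~\ref{lem:ruling}. Hence $c=1$, and $\cO_{\mathscr Y,z}$ is the valuation ring of $w$.
\end{proof}

\subsection{Products of Curves}

We finish by showing that the diagonals cannot be put back in Theorem~\ref{thm:main-intro}. We use one consequence of semistable reduction \cite[Chapter 4]{Berkovich}. Given a semistable model of a smooth proper curve over a complete algebraically closed field, every type~2 point with residue curve of positive genus corresponds to a component of the special fiber.

\begin{proposition}[Failure for products]\label{prop:product}
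Let $X_1,X_2$ be smooth connected curves over $C$. There is a divisorial point $x\in(X_1\times X_2)^{\an}$ such that $\rH(y)$ is uniruled for every point $y$ above $x$ in every finite \'etale cover.
\end{proposition}
\begin{proof}
Choose nonconstant functions $t_i\in C(X_i)$. Give $C(t_1,t_2)$ the Gauss norm for the variables $t_1$ and $(t_2-t_1)/p$. Let $x$ be an extension of this norm to $C(X_1\times X_2)$. It is divisorial, and $\tilde t_1=\tilde t_2$ is transcendental over $k$.

By the K\"unneth formula for fundamental groups in characteristic zero, every connected finite \'etale cover is dominated by a product $Y_1\times Y_2$ of covers. A field with a uniruled finite extension is uniruled. It therefore suffices to treat a point $y\in(Y_1\times Y_2)^{\an}$ above $x$.

Let $y_1$ be its first projection, and let $C'$ be a completed algebraic closure of $\cH(y_1)$. The residue field $k'$ of $C'$ is an algebraic closure of $k(\tilde t_1)$. The point $y$ lifts to a point $y'\in(Y_2)_{C'}^{\an}$ with $\rH(y)\subset\rH(y')$. Comparing transcendence degrees shows that $y'$ has type~2.

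Choose a semistable model over $\cO_C$ of the smooth compactification of $Y_2$, and extend scalars to $\cO_{C'}$. The function field of each component of the resulting special fiber is generated over $k'$ by residue classes of elements of $C(Y_2)$. At $y'$, however, all such residue classes are algebraic over $k(\tilde t_2)=k(\tilde t_1)$, so they lie in $k'$. Thus $y'$ corresponds to no component, and $\rH(y')=k'(\tau)$ is a rational function field.

The finitely generated field $\rH(y)$ is then contained in $E(\tau)$ for some finite extension $E$ of $k(\tilde t_1)$. Both fields have transcendence degree two over $k$. Hence $\rH(y)$ is uniruled.
\end{proof}

\end{document}
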